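\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}


\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SA}{\mathcal{A}}
\newcommand{\SC}{\mathcal{C}}
\newcommand{\SF}{\mathcal{F}}
\newcommand{\SG}{\mathcal{G}}
\newcommand{\SM}{\mathcal{M}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}
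\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\ini}{\operatorname{in}}

\begin{document}
\title{Lagrangian fillings, hyperbolic volume, and twist spuns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\La$ be a closed Legendrian surface in standard contact $\R^5$. We prove that, up to diffeomorphism, only finitely many hyperbolic 3-manifolds occur as orientable exact Lagrangian fillings of $\La$ with vanishing Maslov class. The proof bounds injectivity radius by counting components of the moduli of microlocal rank two sheaves. It bounds volume by showing that the sheaf category of $\La$ remembers certain ratios of Reidemeister torsions of its fillings. We also prove that every connected orientable Maslov zero filling of a twist spun $\Sigma_\varphi(\la)$ is the mapping torus of a surface with boundary $\la$ and Euler characteristic $-\tb(\la)$. This answers the smooth form of a question of Hughes and Roy.
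\end{abstract}

\maketitle

\section{Introduction}

This article concerns the smooth topology of exact Lagrangian fillings of Legendrian surfaces in the standard contact $\R^5$. We show that any one Legendrian surface is filled by only finitely many hyperbolic 3-manifolds. To do so, we extract bounds on hyperbolic geometry from the category of sheaves with singular support on the surface. For surfaces obtained by {\em twist-spinning}, we use the same category to show that the fillings fiber over the circle, whether or not they are hyperbolic.

\subsection{Scientific context}

An orientable exact filling of a Legendrian link $\la\subseteq\R^3$ has Euler characteristic $-\tb(\la)$, by a theorem of Chantraine \cite{Ch}. The topology of a connected filling is thus determined by its oriented boundary. The interesting problem is the Hamiltonian classification, where there can be infinitely many classes \cite{CG} and cluster theory provides a conjectural answer \cite{Ca}.

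One dimension higher, the topology is already a problem. Every compact orientable 3-manifold with boundary fills some Legendrian surface \cite{EGL}, and there is no uniform bound on the number of topological types of fillings of a Legendrian \cite{CGHS}. The Seidel isomorphism bounds the Betti numbers of a filling by the number of Reeb chords \cite{DR}. Floer theory with local coefficients restricts the fundamental group under further hypotheses \cite{CDGG, EL}. Bounds on homology or on numbers of handles cannot give finiteness, since there are infinitely many hyperbolic homology spheres of Heegaard genus two. We know of no earlier result that bounds the hyperbolic volume of fillings of an arbitrary Legendrian surface.

Hughes and Roy \cite{HR} brought cluster theory to this dimension. Given a loop $\varphi$ of Legendrian links and a filling $F$ of $\la$ fixed by $\varphi$, they form a filling $F\times_\varphi S^1$ of the twist spun $\Sigma_\varphi(\la)$. They obtain infinitely many Hamiltonian isotopy classes in this way, and they conjecture a classification by the seeds of a folded cluster algebra. As they point out in \cite[Section 1.2.3]{HR}, the conjecture raises the question of whether all fillings of a twist spun are mapping tori of this kind.

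Our methods have several antecedents. That fillings give open subsets of sheaf moduli is due to \cite{STWZ, JT}. Torsion was used to constrain exact Lagrangians by Abouzaid and Kragh \cite{AK}. Negative curvature obstructs closed Lagrangians in uniruled manifolds, by the Viterbo--Eliashberg theorem \cite{EGH}. Damian \cite{Da} obtained fibering results for closed monotone Lagrangians from Novikov homology.

\subsection{Main results}

Throughout, a {\em filling} is an embedded exact Lagrangian filling that is connected, orientable, and has vanishing Maslov class. The last two conditions are the usual ones for constructing sheaves. Disconnected fillings can be treated one component at a time.

\subsubsection{Hyperbolic fillings}

Given a compact 3-manifold $L$, let $\widehat L$ be the result of capping its boundary spheres with balls. We call $L$ {\em hyperbolic} if the interior of $\widehat L$ admits a complete hyperbolic metric, of finite or infinite volume.

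\begin{theorem}\label{thm: intro_finite}
Every closed Legendrian surface $\La\subseteq(\R^5,\xi_{st})$ has only finitely many hyperbolic fillings up to diffeomorphism.
\end{theorem}

There is no hypothesis on the genus of $\La$, on its number of components, or on its Reeb chords. The fillings are not assumed to be decomposable or regular. The central step is a statement about categories, Theorem~\ref{thm: bounded}, of which the following is a special case.

\begin{theorem}\label{thm: intro_algebra}
Let $\SA$ be a semi-free dg algebra over $\C$ with finitely many generators, and let $c\geq1$. Only finitely many closed orientable hyperbolic 3-manifolds $N$ admit a morphism $\SA\to \operatorname{Mat}_c(\C[\pi_1N])$ along which restriction of scalars is fully faithful on derived categories.
\end{theorem}

The argument runs as follows. The local systems of a given rank on the manifolds $N$ form open subsets of a single Noetherian space. A short geodesic would produce many components in rank two, so the injectivity radius is bounded below. Next, the Reidemeister torsion of $N$ with coefficients in $\alpha^*\otimes\beta$ can be computed in the ambient category whenever the virtual local systems $\alpha$ and $\beta$ both have rank zero. We build $\alpha$ and $\beta$ from symmetric powers of the holonomy, and a formula of M\"uller \cite{Mu} then turns this torsion into a bound on volume.

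\subsubsection{Twist-spun Legendrians}

Let $\theta:\Sigma_\varphi(\la)\to S^1$ be the natural fibration of a twist spun, with fiber $\la$.

\begin{theorem}\label{thm: intro_fiber}
Let $\varphi$ be any Legendrian loop of any Legendrian link $\la$, and let $L$ be a filling of $\Sigma_\varphi(\la)$. Then $\theta$ extends to a smooth fibration $L\to S^1$. Its fiber $F$ satisfies $\chi(F)=-\tb(\la)$, where $\la$ is oriented as $\partial F$.
\end{theorem}

Thus $L$ is an aspherical mapping torus, and its fiber has the Euler characteristic that a filling of $\la$ would have. We assume neither that $\la$ is fillable nor that its sheaf moduli has a cluster structure.

\begin{remark}
Theorems~\ref{thm: intro_finite} and~\ref{thm: intro_fiber} describe $L$ as a smooth manifold. We do not prove that a filling of a twist spun is Hamiltonian isotopic to some $F\times_\varphi S^1$. Our volume bound uses the holonomy of a hyperbolic structure on the whole manifold, so it leaves the following open.
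\end{remark}

\begin{question}
Does Theorem~\ref{thm: intro_finite} hold without the word ``hyperbolic''?
\end{question}

\subsection{Organization}

Section~\ref{sec: top} collects the results we need from 3-manifold topology, and Section~\ref{sec: sheaves} does the same for sheaves and their moduli. In Section~\ref{sec: torsion} we recover ratios of torsions from the sheaf category. Theorems~\ref{thm: intro_finite} and~\ref{thm: intro_algebra} are proved in Section~\ref{sec: hyperbolic}, and Theorem~\ref{thm: intro_fiber} in Section~\ref{sec: spuns}.

\section{Background - Topology}\label{sec: top}

All 3-manifolds in this article are orientable.

\subsection{Reidemeister torsion}

Let $X$ be a finite CW complex, with a fixed lift of each cell to the universal cover. Let $E$ be a local system of finite-dimensional vector spaces with $H^*(X;E)=0$. We write $\tau(X;E)$ for the torsion of the cellular cochain complex, taken up to sign; see \cite{Tu}. In our convention, an isomorphism from degree one to degree two contributes its determinant. Torsion is multiplicative in direct sums. A homotopy equivalence between finite based free complexes over a ring $R$ has a torsion in $K_1(R)$, which measures the ratio of their torsions under any acyclic specialization.

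We use the following consequence of the Farrell--Jones conjecture.

\begin{theorem}[\cite{BL}]\label{thm: FJ}
If $G$ is a torsion-free $\mathrm{CAT}(0)$ group, then $K_0(\C[G])=\Z$, and every class in $K_1(\C[G])$ is represented by a unit $zg$ with $z\in\C^*$ and $g\in G$.
\end{theorem}

This applies to $\pi$ and to $\pi\times\pi$ when $\pi$ is the fundamental group of a closed hyperbolic manifold. We also use the vanishing theorem for twisted Alexander polynomials of Friedl and Vidussi, in contrapositive form.

\begin{theorem}[Theorem 1.1, \cite{FV}]\label{thm: FV}
Let $L$ be a compact connected 3-manifold whose boundary consists of tori, and let $0\neq\phi\in H^1(L;\Z)$. Let $g\in\pi_1L$ act on $\C(s)$ by $s^{\phi(g)}$. If $H^*(L;\sigma\otimes\C(s))=0$ for every complex representation $\sigma$ with finite image, then $\phi$ is induced by a fibration $L\to S^1$.
\end{theorem}

\subsection{Torsion and volume}

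Let $V_j$ be the irreducible representation of $\PGL_2(\C)$ of dimension $2j+1$. It is self-dual, and
\begin{equation}\label{eq: CG}
V_m\otimes V_n\cong\bigoplus_{j=|m-n|}^{m+n}V_j.
\end{equation}
On a closed hyperbolic 3-manifold $N$, the holonomy makes $V_j$ into a local system. It is irreducible, since the holonomy is Zariski dense.

\begin{theorem}[\cite{Ra, Mu}; see also \cite{MP}]\label{thm: Muller}
Let $N$ be a closed hyperbolic 3-manifold. Then $H^*(N;V_j)=0$ for $j\geq1$. For $j\geq3$,
\[
u_j(N):=\log\left|\frac{\tau(N;V_j)}{\tau(N;V_{j-1})}\right|
=\frac{2j}{\pi}\vol(N)-\sum_\gamma\log\left|1-e^{-j\ell_\C(\gamma)}\right|.
\]
The sum is over oriented prime closed geodesics, and $\ell_\C$ denotes complex length.
\end{theorem}

The torsion in \cite{MP} is the reciprocal of ours.

\subsection{Dehn filling}

The {\em normalized length} of a slope on a cusp is its length on a flat cross-section scaled to have area one. If $s$ consists of one slope on each cusp, with normalized lengths $l_1,\dots,l_p$, put $l(s)=(\sum l_i^{-2})^{-1/2}$. We need the following uniform estimates, stated with weakened constants.

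\begin{theorem}[\cite{HK}; Corollary 6.13, \cite{FPS}]\label{thm: HK}
Let $Y$ be a cusped hyperbolic 3-manifold of finite volume.
\begin{enumerate}[(i)]
\item If $l(s)\geq8$, then the Dehn filling $Y(s)$ is hyperbolic, and the cores of the solid tori are isotopic to a geodesic link of total length less than one.
\item If $Y$ has one cusp, then its complete structure deforms continuously through hyperbolic cone structures on $Y(s)$, singular along the core, with cone angle running over $(0,2\pi l(s)/8]$.
\item If $\gamma$ is a prime closed geodesic of length $\ell<0.09$ in a closed hyperbolic 3-manifold, then its complement is hyperbolic and its meridian $s$ satisfies $l(s)^2>2\pi/\ell-17$.
\end{enumerate}
\end{theorem}

Part (ii) is the radial deformation of \cite{HK}, which reaches every real surgery coefficient of normalized length greater than $7.5832$. Note that it allows cone angles greater than $2\pi$.

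\section{Background - Sheaves and Moduli}\label{sec: sheaves}

\subsection{Categories of finite type}

Our categories are cocomplete dg derived categories over $\C$, and $\Hom$ between objects denotes the derived morphism complex. We call a functor {\em bicontinuous} if it preserves limits and colimits. Bicontinuous functors to $D(\C)$ are exactly those corepresented by compact objects.

Following To\"en and Vaqui\'e \cite{TV}, a category $\SC$ has {\em finite type} if $\SC\simeq D(\SA)$ for a dg algebra $\SA$ that is a homotopy retract of a semi-free dg algebra with finitely many generators. Any conservative bicontinuous functor $\omega:\SC\to D(\C)$ is then the forgetful functor for some such $\SA$. Finite type is preserved by fiber products along bicontinuous functors, as these correspond to pushouts of the categories of compact objects. The category $\Loc(X)$ of locally constant complexes of sheaves on a finite CW complex has finite type.

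\begin{theorem}[Section 3, \cite{TV}]\label{thm: TV}
Let $\SC$ have finite type and let $\omega$ be as above. The objects $X$ with $\omega X$ perfect are parametrized by a locally geometric derived stack $\SM(\SC)$, locally of finite presentation, with tangent complex $\Hom(X,X)[1]$. For each $n$, the objects with $\omega X\simeq\C^n$ form a quasi-compact open substack. The complexes $\Hom(X,Y)$ form a perfect complex on $\SM(\SC)\times\SM(\SC)$.
\end{theorem}

In particular, these quasi-compact substacks and their products have Noetherian underlying spaces. For connected $X$, the open substack $\Loc_r(X)\subseteq\SM(\Loc(X))$ of rank $r$ local systems has classical truncation $\Hom(\pi_1X,\GL_r)/\GL_r$. The next lemma is the principle behind the toric charts of \cite{STWZ}.

\begin{lemma}\label{lem: open}
A fully faithful bicontinuous functor $\SC'\to\SC$ between categories of finite type induces an open immersion $\SM(\SC')\to\SM(\SC)$.
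\end{lemma}

\begin{proof}
The functor and its left adjoint commute with extension of scalars, so it remains fully faithful over any base. The map of stacks is therefore a monomorphism. It identifies tangent complexes, so it is \'etale, and an \'etale monomorphism is an open immersion.
\end{proof}

\subsection{Sheaves from fillings}

Regard $\La\subseteq\R^5=J^1\R^2$ as a Legendrian in the cosphere bundle of $\R^3$. After a small isotopy it is subanalytic. Let $\Sh_\La$ be the category of complexes of sheaves on $\R^3$ with compact support and singular support in $\La$.

Choose a triangulation of $S^3=\R^3\cup\{\infty\}$ whose conormals contain $\La$. The sheaves constructible with respect to it are the modules over a finite poset. Among these, $\Sh_\La$ is cut out by the vanishing of finitely many microstalks and of the stalk at $\infty$. All of these functors are bicontinuous \cite[Section 4]{GPS}, so $\Sh_\La$ has finite type.

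A Maslov potential and a spin structure on $\La$ determine the bicontinuous {\em microlocal monodromy} functor $m_\La:\Sh_\La\to\Loc(\La)$. It is conservative, because a locally constant sheaf on $\R^3$ with compact support is zero.

\begin{theorem}[\cite{JT, Li}]\label{thm: quantization}
Let $L$ be a filling of $\La$, equipped with a Maslov potential and a spin structure. There is a fully faithful functor $\Phi_L:\Loc(L)\to\Sh_\La$ such that $m_\La\circ\Phi_L$ is restriction to $\La$. Here $m_\La$ is defined by the data induced from $L$.
\end{theorem}

Since $m_\La$ is conservative and bicontinuous, $\Phi_L$ is bicontinuous. Every filling admits the required data, as orientable 3-manifolds are spin.

\begin{lemma}\label{lem: potentials}
Up to an overall shift, the fillings of $\La$ induce only finitely many functors $m_\La$.
\end{lemma}

\begin{proof}
There are finitely many spin structures on $\La$. Fix a reference Maslov potential, and let $\omega$ be the sum of the microstalks at one point of each component of $\La$. Write $\Sh_\La=D(\SA)$ with forgetful functor $\omega$, where $\SA$ is a retract of a finitely generated semi-free algebra $\SA'$.

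For a filling $L$ we have $\omega\Phi_L(\C)\simeq V=\bigoplus_i\C[d_i]$, where the integers $d_i$ compare the induced potential with the reference one. Since $\SA'$ is cofibrant, the module $\Phi_L(\C)$ comes from a strict action of $\SA'$ on $V$. Suppose the set $\{d_i\}$ has a gap larger than the absolute degree of every generator of $\SA'$. Then this action splits as a direct sum, contradicting $H^0\Hom(\Phi_L\C,\Phi_L\C)=H^0(L)=\C$. Hence the differences $d_i-d_j$ are bounded.
\end{proof}

\section{Torsion from Sheaves}\label{sec: torsion}

In this section we isolate the property shared by the fillings of a fixed Legendrian surface. We then show that it controls ratios of Reidemeister torsions.

\subsection{Bounded sets of 3-manifolds}

\begin{definition}
A category $\SC$ of finite type is {\em cellular} if the bifunctor $\Hom(X,Y)$ has a finite filtration with graded pieces $\Hom_\C(\omega_aX,\omega'_aY)$, for some bicontinuous functors $\omega_a,\omega_a':\SC\to D(\C)$.
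\end{definition}

\begin{definition}\label{def: bounded}
A set of closed connected 3-manifolds is {\em bounded} if there are a cellular category $\SC$, a conservative bicontinuous functor $\omega:\SC\to D(\C)$, and an integer $c\geq1$ with the following property. Each member $N$ admits a fully faithful bicontinuous functor $\Phi_N:\Loc(N)\to\SC$ such that $\omega\Phi_N(E)\simeq\C^{cr}$ whenever $E$ is a local system of rank $r$.
\end{definition}

Given a bounded set, let $\SM_r\subseteq\SM(\SC)$ be the substack on which $\omega X\simeq\C^{cr}$. It is Noetherian and does not depend on $N$. By Lemma~\ref{lem: open}, it contains every $\Loc_r(N)$ as an open substack.

\begin{proposition}\label{prop: closing}
Let $\La\subseteq\R^5$ be a closed Legendrian surface. Let $W$ be a compact 3-manifold with $\partial W=\La$, each of whose components has connected nonempty boundary. As $L$ ranges over the fillings of $\La$, the manifolds $L\cup_\La W$ form a finite union of bounded sets.
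\end{proposition}

\begin{proof}
By Lemma~\ref{lem: potentials} we may restrict to fillings inducing a given $m_\La$. The category
\[
\SC=\Sh_\La\times_{\Loc(\La)}\Loc(W)
\]
has finite type. For sheaves constructible with respect to a finite triangulation, the bar resolution filters $\Hom(X,Y)$ with one graded piece $\Hom_\C(X_{s_0},Y_{s_p})[-p]$ for each chain of simplices $s_0<\dots<s_p$. Thus $\Sh_\La$, $\Loc(\La)$ and $\Loc(W)$ are cellular. Morphism complexes in $\SC$ are fiber products of morphism complexes in these three categories, so $\SC$ is cellular as well.

Let $\omega$ be the projection to $\Loc(\La)$, followed by the sum of the stalks at one point in each of the $c$ components of $\La$. This functor is conservative and bicontinuous. For $N=L\cup_\La W$ we have $\Loc(N)=\Loc(L)\times_{\Loc(\La)}\Loc(W)$. By Theorem~\ref{thm: quantization}, the functor $\Phi_N=\Phi_L\times\mathrm{id}$ has the required properties.
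\end{proof}

\subsection{Invariance of torsion ratios}

The category $\SC$ does not provide preferred bases for its morphism complexes. The next proposition says that the resulting ambiguity in torsion cancels on virtual objects of rank zero, much as it does in the Deligne pairing of line bundles on a curve.

\begin{proposition}\label{prop: ratio}
Let $N$ and $N'$ be hyperbolic members of a bounded set. Let $E_m$ and $E'_m$ be finitely many local systems of ranks $r_m$ on $N$ and $N'$, with $\Phi_NE_m\simeq\Phi_{N'}E'_m$. Assume that $H^*(N;E_m^*\otimes E_n)=0$ for $m\neq n$. Let $(\alpha_m)$ and $(\beta_n)$ be integer vectors with disjoint supports such that $\sum\alpha_mr_m=\sum\beta_nr_n=0$. Then
\[
\sum_{m,n}\alpha_m\beta_n\log|\tau(N;E_m^*\otimes E_n)|
=\sum_{m,n}\alpha_m\beta_n\log|\tau(N';E_m'^*\otimes E'_n)|.
\]
\end{proposition}

\begin{proof}
The right side is defined, by full faithfulness. We express the left side in terms of the objects $X_m=\Phi_NE_m$ alone.

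A {\em metric} on $X_m$ will mean a norm on each of the determinant lines $\det\omega_aX_m$ and $\det\omega_a'X_m$. Metrics induce a norm on
\[
\bigotimes_a\det\Hom_\C(\omega_aX_m,\omega_a'X_n)\cong
\bigotimes_a(\det\omega_aX_m)^{-\chi(\omega'_aX_n)}\otimes(\det\omega'_aX_n)^{\chi(\omega_aX_m)}.
\]
The filtration identifies this line with $\det\Hom(X_m,X_n)$. For $m\neq n$ the complex $\Hom(X_m,X_n)$ is acyclic, so this norm determines the absolute value of its torsion. Let $t_{mn}$ be the logarithm of that number, and set $t=\sum\alpha_m\beta_nt_{mn}$.

We first show that $t$ is independent of the metrics. Put $\pi=\pi_1N$, so that $\Loc(N)=D(\C[\pi])$. The functors $\omega_a\Phi_N$ and $\omega'_a\Phi_N$ are bicontinuous. They are therefore of the form $P_a\otimes_\pi-$ and $P'_a\otimes_\pi-$ for perfect complexes $P_a,P_a'$ of right $\C[\pi]$-modules. By Theorem~\ref{thm: FJ}, we may take these complexes to be finite and free. Hence $\chi(\omega_aX_m)$ and $\chi(\omega'_aX_m)$ are fixed multiples of $r_m$. A change of metrics thus changes $t_{mn}$ by an expression of the form
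\begin{equation}\label{eq: error}
x_mr_n+r_my_n,\qquad x_m,y_n\in\R,
\end{equation}
and such expressions contribute zero to $t$.

We now compute $t$, using the metrics given by bases of $P_a$, $P_a'$ and $E_m$. To a complex $B$ of $\C[\pi]$-bimodules associate the bifunctor
\[
(E,E')\longmapsto\Hom_\pi(B\otimes_\pi E,E')=\Hom_{\pi\times\pi}(B,\Hom_\C(E,E')).
\]
This association is exact. It is also fully faithful, by the Yoneda lemma and the identification of bimodules with colimit-preserving functors. Since $\Phi_N$ is fully faithful, the bifunctor $\Hom(\Phi_NE,\Phi_NE')$ comes from the diagonal bimodule $\C[\pi]$. Its graded pieces come from the based free complexes $(P_a')^\vee\otimes_\C P_a$. It follows that the diagonal bimodule is equivalent to an iterated extension $B$ of these complexes. The complex $B$ is finite, free and based over $\C[\pi\times\pi]$. By construction, $t_{mn}$ is the logarithm of the absolute torsion of $\Hom_{\pi\times\pi}(B,E_m^*\otimes E_n)$.

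A second finite based free resolution $B_0$ of the diagonal bimodule is obtained by inducing the cellular chain complex of $\widetilde N$ along the diagonal $\pi\to\pi\times\pi$. It computes $\tau(N;E_m^*\otimes E_n)$. By Theorem~\ref{thm: FJ}, the torsion of the homotopy equivalence $B\simeq B_0$ is represented by a unit $z\cdot(g,g')$. This unit acts on $E_m^*\otimes E_n$ with determinant
\[
z^{r_mr_n}\,\det E_m(g)^{-r_n}\,\det E_n(g')^{r_m}.
\]
So $t_{mn}-\log|\tau(N;E_m^*\otimes E_n)|$ is again of the form \eqref{eq: error}, and $t$ equals the left side of the claimed identity. The same argument for $N'$ shows that $t$ equals the right side.
\end{proof}

\section{Hyperbolic Fillings}\label{sec: hyperbolic}

The goal of this section is the following theorem, from which we deduce Theorems~\ref{thm: intro_finite} and~\ref{thm: intro_algebra}.

\begin{theorem}\label{thm: bounded}
A bounded set contains only finitely many hyperbolic 3-manifolds up to diffeomorphism.
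\end{theorem}

Fix a bounded set, and let $\mathcal N$ be the set of its hyperbolic members.

\subsection{Bounding the injectivity radius}

\begin{lemma}\label{lem: inj}
There is an $\epsilon>0$ such that every $N\in\mathcal N$ has injectivity radius at least $\epsilon$.
\end{lemma}

\begin{proof}
Let $n_2$ be the number of irreducible components of $\SM_2$. Since $\Loc_2(N)$ is open in $\SM_2$, the variety $\Hom(\pi_1N,\GL_2(\C))$ has at most $n_2$ connected components.

Suppose that the shortest closed geodesic $\gamma$ of $N$ has length $\ell<0.09$, and let $l$ be the normalized length of its meridian. Theorem~\ref{thm: HK}(ii) gives cone structures on $N$ with angle $\vartheta\in(0,2\pi l/8]$ along $\gamma$. Their holonomies form a path $\rho_\vartheta:\pi_1(N\setminus\gamma)\to\PGL_2(\C)$. When $\vartheta=2\pi i$ with $i\in\Z$, the meridian acts trivially, so $\rho_{\vartheta}$ descends to $\pi_1N$. The developing map then extends to an equivariant map $\widetilde N\to\mathbb H^3$, branched along the lifts of $\gamma$. The volume of the representation $\rho_{\vartheta}$ is therefore the volume of the cone structure.

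By the Schl\"afli formula, this volume is strictly decreasing in $\vartheta$. The volume of representations of a closed manifold is locally constant \cite{BCG}. Hence the representations $\rho_{2\pi i}$, for $1\leq i\leq l/8$, lie in distinct connected components of $\Hom(\pi_1N,\PGL_2(\C))$.

The holonomy of the complete structure on $N\setminus\gamma$ lifts to $\SL_2(\C)$, so the whole path does. The lifted meridian is conjugate to $\pm\operatorname{diag}(e^{\sqrt{-1}\vartheta/2},e^{-\sqrt{-1}\vartheta/2})$, with a constant sign. It is thus the identity at $\vartheta=2\pi i$ for all $i$ of one parity. These lifts lie in distinct components of $\Hom(\pi_1N,\GL_2(\C))$, which gives $\lfloor l/16\rfloor\leq n_2$. Theorem~\ref{thm: HK}(iii) now bounds $\ell$ from below.
\end{proof}

\subsection{Bounding the volume}

In the representation ring of $\PGL_2(\C)$, put $e_j=V_j-V_{j-1}$. Its character is $q^j+q^{-j}$. For $k\geq3$, the virtual representations
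\[
\alpha=e_{4k}-e_{2k},\qquad\beta=e_{3k}-e_k
\]
have rank zero and no common constituent. Their product is
\begin{equation}\label{eq: product}
\alpha\beta=e_{7k}-2e_{5k}+e_k.
\end{equation}
In the notation of Theorem~\ref{thm: Muller}, the logarithm of the absolute torsion of $\alpha\beta$ is
\[
\Theta_k(N)=u_{7k}(N)-2u_{5k}(N)+u_k(N).
\]

\begin{lemma}\label{lem: theta_volume}
There is a $k\geq3$ such that $|\Theta_k(N)|\geq\vol(N)$ for all $N\in\mathcal N$.
\end{lemma}

\begin{proof}
Let $\epsilon$ be as in Lemma~\ref{lem: inj}, and let $v(R)$ be the volume of a ball of radius $R$ in $\mathbb H^3$. A maximal $\epsilon$-separated subset of $N$ has at most $\vol(N)/v(\epsilon/2)$ points. A closed geodesic of length at most $R$ is freely homotopic to a loop of length at most $R+2\epsilon$ based at one of these points. At each point there are at most $v(R+3\epsilon)/v(\epsilon)$ homotopy classes of such loops. So $N$ has at most $C_1\vol(N)e^{2R}$ closed geodesics of length at most $R$, where $C_1$ depends only on $\epsilon$. For all $j\geq3$, it follows that
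\[
\sum_\gamma\Bigl|\log\bigl|1-e^{-j\ell_\C(\gamma)}\bigr|\Bigr|
\leq\sum_\gamma\frac{e^{-3\ell(\gamma)}}{1-e^{-\epsilon}}\leq C_2\vol(N),
\]
with $C_2$ again depending only on $\epsilon$. Since $7k-10k+k=-2k$, Theorem~\ref{thm: Muller} gives $|\Theta_k(N)|\geq(4k/\pi-4C_2)\vol(N)$. Take $k$ large.
\end{proof}

It remains to bound $\Theta_k$. If $b_1(N)=0$, each $V_m$ is an isolated point of $\SM_{2m+1}$, and Proposition~\ref{prop: ratio} applies directly. In general, $V_m$ moves in a torus of twists. The tori of two manifolds may then overlap without their origins corresponding, as happens for cluster charts. We deal with this by keeping track of where cohomology jumps.

\begin{proposition}\label{prop: theta_finite}
For each $k\geq3$, the function $\Theta_k$ takes finitely many values on $\mathcal N$.
\end{proposition}

\begin{proof}
For $N\in\mathcal N$, let $T$ be the identity component of $\Hom(\pi_1N,\C^*)$.

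\smallskip
\noindent\textbf{Step 1: Charts and divisors.} Put $r=2m+1$. Twisting $V_m$ by a character and conjugating defines a map $\PGL_r\times T\to\Hom(\pi_1N,\GL_r)$. It is injective, because $V_m$ is irreducible and the only character contained in $V_m\otimes V_m$ is the trivial one. By \eqref{eq: CG} and Theorem~\ref{thm: Muller}, we have $H^1(N;V_m\otimes V_m)=H^1(N;\C)$. The map is therefore an isomorphism on Zariski tangent spaces. Its source is smooth, so it is an open immersion. Consequently the objects $\Phi_N(V_m\otimes\eta)$, for $\eta\in T$, form an irreducible open substack $O_m(N)\subseteq\SM_{2m+1}$ with underlying space $T$.

For $j\geq1$ and any $\eta\in T$, irreducibility and Poincar\'e duality show that $H^*(N;V_j\otimes\eta)$ is concentrated in degrees one and two. Locally on $T$, the cochain complex is thus equivalent to a square matrix in these degrees. It follows that $\tau_j(\eta)=\tau(N;V_j\otimes\eta)$ extends to a regular function on $T$, whose zero set $D_j$ is the locus where the cohomology is nonzero. By Theorem~\ref{thm: Muller}, $D_j$ does not contain $1$. It is therefore a hypersurface, possibly empty.

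\smallskip
\noindent\textbf{Step 2: Finitely many types.} Call $(m,n,j)$ {\em admissible} if $m$ and $n$ are distinct integers in $[0,11k]$ and $|m-n|\leq j\leq m+n$. Let $J_{mn}\subseteq\SM_{2m+1}\times\SM_{2n+1}$ be the closed set of pairs $(X,Y)$ with $\Hom(X,Y)\not\simeq0$. It does not depend on $N$. By \eqref{eq: CG}, its intersection with $O_m(N)\times O_n(N)$ is the union over admissible $j$ of the hypersurfaces
\[
\{(\eta_1,\eta_2)\in T\times T:\ \eta_2/\eta_1\in D_j\}.
\]
The closure $J_{mn}^j(N)$ of such a hypersurface is thus a union of irreducible components of $J_{mn}$. Likewise, the closure of $O_m(N)$ is an irreducible component of $\SM_{2m+1}$. Define the {\em type} of $N$ to be the list of all these closures.There are finitely many types, since the spaces involved are Noetherian. So it suffices to fix $N'\in\mathcal N$ and to show that $\Theta_k$ takes finitely many values on manifolds $N$ of the same type as $N'$. We use primes for the data attached to $N'$.

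\smallskip
\noindent\textbf{Step 3: Comparing origins.} The overlap of $O_m(N)$ and $O_m(N')$ gives a homeomorphism $\mu_m:U_m\to U'_m$ between dense open subsets of $T$ and $T'$, with
\[
\Phi_N(V_m\otimes\eta)\simeq\Phi_{N'}(V_m\otimes\mu_m(\eta)).
\]
The equality $J^j_{mn}(N)=J^j_{mn}(N')$ implies that, for admissible $(m,n,j)$ and $\eta\in U_m$,
\begin{equation}\label{eq: divisors}
\mu_n(\eta D_j\cap U_n)=\mu_m(\eta)D'_j\cap U'_n.
\end{equation}
For $\nu$ in a dense open subset of $T'$, every component of $\nu D_j'$ meets $U'_n$. We can therefore choose one point $\eta\in\bigcap_mU_m$ such that, writing $\nu_m=\mu_m(\eta)$, the right side of \eqref{eq: divisors} is dense in $\nu_mD_j'$ for every admissible triple.

Let $0\leq m<4k$ and $2\leq j\leq7k$, and put $n=m+j$. Both $(m,n,j)$ and $(m+1,n,j)$ are admissible. The left side of \eqref{eq: divisors} does not depend on $m$, so $\nu_mD'_j=\nu_{m+1}D'_j$. Let $G_j\subseteq T'$ be the algebraic group of translations preserving $D_j'$. We conclude that
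\begin{equation}\label{eq: stabilizer}
\nu_n/\nu_m\in G_j\qquad\text{for all }0\leq m,n\leq4k\text{ and }2\leq j\leq7k.
\end{equation}

The identity component of $G_j$ preserves each component of $D'_j$, and hence the divisor of $\tau'_j$. Translations do not change Newton polytopes, so this identity component multiplies $\tau'_j$ by the values of a character. The function
\[
f_j(\nu)=\log|\tau'_j(\nu)\,\tau'_j(\nu^{-1})|
\]
is thus constant on each component of $G_j$. It is finite there because $1\notin D_j'$. So $f_j(G_j)$ is a finite set of real numbers that depends only on $N'$.

\smallskip
\noindent\textbf{Step 4: Comparing torsions.} Write $\alpha=\sum\alpha_mV_m$ and $\beta=\sum\beta_nV_n$. The local systems $E_m=V_m\otimes\eta$ and $E'_m=V_m\otimes\nu_m$ satisfy the hypotheses of Proposition~\ref{prop: ratio}, by \eqref{eq: CG} and Theorem~\ref{thm: Muller}. Apply that proposition to $(\alpha,\beta)$ and to $(\beta,\alpha)$, and add the results. On $N$ the character $\eta$ cancels, so \eqref{eq: product} gives
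\[
2\Theta_k(N)=\sum_{m,n}\alpha_m\beta_n\sum_{j=|m-n|}^{m+n}f_j(\nu_n/\nu_m).
\]
Every nonzero term has $m,n\leq4k$ and $2\leq k-1\leq j\leq7k$. By \eqref{eq: stabilizer}, the right side belongs to a finite set determined by $N'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: bounded}]
Lemma~\ref{lem: inj} bounds the injectivity radius from below. Lemma~\ref{lem: theta_volume} and Proposition~\ref{prop: theta_finite} bound the volume from above. Only finitely many closed hyperbolic 3-manifolds satisfy both bounds \cite[Chapter 5]{Th}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: intro_algebra}]
The diagonal bimodule of $\SA$ has a semi-free resolution with one generator for each generator of $\SA$, and one more. Hence $D(\SA)$ is cellular. The functors $E\mapsto E^{\oplus c}$ show that the manifolds in the statement form a bounded set.
\end{proof}

\subsection{Manifolds with boundary}

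We can now prove Theorem~\ref{thm: intro_finite}, which we recall.

\begin{theorem}
Every closed Legendrian surface $\La\subseteq(\R^5,\xi_{st})$ has only finitely many hyperbolic fillings up to diffeomorphism.
\end{theorem}

\begin{proof}
Suppose that $L_1,L_2,\dots$ are pairwise non-diffeomorphic hyperbolic fillings. The manifolds $\widehat L_i$ are then pairwise non-diffeomorphic as well. They are irreducible, and their incompressible tori are boundary parallel. After passing to a subsequence, all the $L_i$ induce the same functor $m_\La$, and no $\widehat L_i$ is a handlebody or $T^2\times[0,1]$. We will close them up to hyperbolic manifolds using a finite list of caps $W$.

\smallskip
\noindent\textbf{Step 1: Compressing disks.} Let $S$ be a component of $\La$ of genus at least two. The holonomy of $\widehat L_i$ lifts to a faithful representation in $\SL_2(\C)$. So a loop in $S$ is null-homotopic in $L_i$ if and only if its microlocal monodromy is trivial on all of $\Loc_2(L_i)\subseteq\SM(\Sh_\La)$. Triviality of this monodromy is a closed condition. The closure of $\Loc_2(L_i)$ is a union of irreducible components of the Noetherian stack of microlocal rank two sheaves. Passing to a subsequence, we may thus assume that $\ker(\pi_1S\to\pi_1L_i)$ is independent of $i$, for every $S$.

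This kernel determines the characteristic compression body $C_S$ of $S$, up to diffeomorphism fixing $S$ \cite{Bo}. Let $C$ be the disjoint union of the $C_S$, and let $\partial_-C$ be its inner boundary. Then $\widehat L_i=C\cup L_i'$, glued along the incompressible surface $\partial_-C$, where $C$ does not depend on $i$.

\smallskip
\noindent\textbf{Step 2: Components of higher genus.} Glue a handlebody $H_S$ to $C_S$ along $S$. By a theorem of Myers \cite{My}, $H_S\cup C_S$ contains a knot $K_S$ whose exterior $X_S$ has no essential spheres, disks, annuli or tori. The body $C_S$ is a regular neighborhood of the union of its inner boundary and some arcs. By general position, we may isotope $K_S$ into $H_S$.

Let $Y_i$ be the union of $\widehat L_i$ with the exteriors of the knots $K_S\subseteq H_S$. Equivalently, $Y_i$ is obtained by gluing the $X_S$ to $L'_i$ along $\partial_-C$. If there are no components $S$, then $Y_i=\widehat L_i$, and its hyperbolic structure has finite volume.

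Otherwise, $Y_i$ is irreducible with toroidal boundary, and $\partial_-C$ is incompressible in it. Any torus in $\partial_-C$ cuts off a collar of a component of $\partial Y_i$. An incompressible torus in $Y_i$ can be isotoped off $\partial_-C$, since the $X_S$ have no essential annuli, and so it is boundary parallel. The manifold $Y_i$ is not Seifert fibered, as it contains the $\pi_1$-injective hyperbolic pieces $X_S$. By Thurston's hyperbolization theorem, $Y_i$ is hyperbolic of finite volume.

A finite volume hyperbolic 3-manifold contains finitely many isotopy classes of closed incompressible surfaces of a given topological type \cite{JO}. Hence $Y_i$ determines $L_i'$ up to finitely many choices. It then also determines $\widehat L_i$ up to finitely many choices, since $\widehat L_i$ is obtained from $L_i'$ by attaching a fixed number of 1-handles. So there are infinitely many diffeomorphism types among the $Y_i$.

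\smallskip
\noindent\textbf{Step 3: Cusps.} The boundary of $Y_i$ is a fixed collection of $p\geq0$ tori, namely the tori in $\La$ and those around the knots $K_S$. On a flat torus, two slopes of normalized length less than $8\sqrt p$ meet fewer than $64p$ times. The number of such slopes is therefore at most some $n(p)$, independent of the flat metric \cite[Lemma 8.2]{Ag}. Fix $n(p)+1$ slopes on each of the $p$ tori. For every $i$, we can select from these a tuple $s_i$ with $l(s_i)\geq8$ in $Y_i$. If $p=0$, there is nothing to select.

By Theorem~\ref{thm: HK}(i), the manifold $N_i=Y_i(s_i)$ is closed and hyperbolic, and $Y_i$ is the exterior of a geodesic link of length less than one in $N_i$. By construction $N_i=L_i\cup_\La W$, where $W$ belongs to a finite list. Proposition~\ref{prop: closing} and Theorem~\ref{thm: bounded} leave finitely many possibilities for $N_i$. Each of them has finitely many geodesics of length less than one. So there are finitely many possibilities for $Y_i$, contradicting Step 2.
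\end{proof}

\section{Fillings of Twist Spuns}\label{sec: spuns}

In this section we prove Theorem~\ref{thm: intro_fiber}. Let $\varphi=\{\la_\theta\}_{\theta\in S^1}$ be a loop of Legendrian links with $\la_0=\la$, whose fronts lie in the half-plane $Q=\{x>0\}$. Identify $Q\times S^1$ with the complement of the vertical axis in $\R^3$. The twist spun $\La=\Sigma_\varphi(\la)$ is the Legendrian surface whose front meets $Q\times\{\theta\}$ in the front of $\la_\theta$ \cite{EK, HR}.

Fix a filling $L$ of $\La$. We write $\Phi=\Phi_L$, $\SF=\Phi(\C)$, $H=H_1(L;\Z)/\text{torsion}$, and $K=\C(t)$.

\subsection{Extending the angular class}

The projection of $L$ to $\R^3$ may meet the axis, so the angle $\theta$ need not be defined on $L$. Sheaves in $\Sh_\La$, however, vanish on the unbounded component of the complement of the front. They are thus supported in $Q\times S^1$, and we may tensor them with the rank one local system $\mathcal L_t$ that has monodromy $t$ around the axis.

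\begin{lemma}\label{lem: character}
There is a character $\eta_t:H\to K^*$ such that $\Phi(\eta_t^{-1})\simeq\SF\otimes\mathcal L_t^{-1}$ over $K$. The class $\phi\in H^1(L;\Z)$ defined by $\phi(h)=\operatorname{ord}_{t=0}\eta_t(h)$ restricts to the class of $\theta$ on $\La$.
\end{lemma}

\begin{proof}
The sheaves $\SF\otimes\mathcal L_t^{-1}$ define a map $\C^*\to\SM(\Sh_\La)$. It sends $1$ into $\Loc_1(L)$, which is open by Lemma~\ref{lem: open}. Over a Zariski neighborhood of $t=1$, the family therefore comes from a family of characters $\eta_t^{-1}$ of $\pi_1L$. These are trivial on torsion, because $\eta_1$ is trivial. Applying $m_\La$ shows that $\eta_t$ sends a loop in $\La$ of winding number $w$ to $t^w$.
\end{proof}

The curve $\eta_t$ might not be a one-parameter subgroup. We will only need its behavior near $t=0$.

\subsection{Twisted torsions of the filling}

For $0\neq f\in\C[H]$, let $\ini_\phi(f)$ be the sum of the terms of $f$ on which $\phi$ is least. This operation is multiplicative, so it extends to the fraction field $\C(H)$. Let $\kappa$ be the automorphism of $K[H]$, and of its fraction field, given by $h\mapsto\eta_t(h)h$. By a monomial we mean a nonzero scalar multiple of an element of $H$.

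\begin{lemma}\label{lem: monic}
For every finite-dimensional complex representation $\sigma$ of $\pi_1L$, the local system $\sigma\otimes\C(H)$ is acyclic. If $\tau_\sigma\in\C(H)$ is its torsion, then $\ini_\phi(\tau_\sigma)$ is a monomial.
\end{lemma}

\begin{proof}
Let $\SG=\Phi(\sigma\otimes\C[H])$. Stalk functors are bicontinuous, so $\SG$ is a constructible sheaf with perfect stalks over $\C[H]$. Write $\SF_0$ and $\SG_0$ for the restrictions to $Q\times\{0\}$. The complex $P=\Hom(\SF_0,\SG_0)$ is perfect over $\C[H]$, and we represent it by a finite free complex.

Over an interval in $S^1$, the surface $\La$ is the trace of a Legendrian isotopy. Restricting sheaves from such an interval to one half-plane is an equivalence of categories \cite[Proposition 3.12]{GKS}. Hence $\theta_*\mathcal{H}om(\SF,\SG)$ is locally constant on $S^1$, with stalk $P$. Represent its monodromy by a chain map $M:P\to P$. Twisting $\SF$ by $\mathcal L_t^{-1}$ multiplies $M$ by $t$. Full faithfulness and Lemma~\ref{lem: character} then give an equivalence of complexes of $K[H]$-modules
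\[
C^*(L;\eta_t\otimes\sigma\otimes K[H])\simeq\operatorname{Cone}\bigl(1-tM:P\otimes_\C K\to P\otimes_\C K\bigr)[-1].
\]
Over the fraction field of $K[H]$, the right side is acyclic with torsion
\[
\zeta=\prod_i\det(1-tM|_{P^i})^{(-1)^{i+1}}.
\]
The left side is the base change of $C^*(L;\sigma\otimes\C[H])$ along $\kappa$. So $\sigma\otimes\C(H)$ is acyclic. The torsions of the two sides differ by a unit of $K[H]$, which means that
\begin{equation}\label{eq: zeta}
\kappa(\tau_\sigma)=a(t)\,h_0\,\zeta\qquad\text{for some }a\in K^*\text{ and }h_0\in H.
\end{equation}

Expand both sides as Laurent series in $t$ with coefficients in $\C(H)$. Since $\zeta=1+O(t)$, the leading coefficient on the right is a monomial. The leading coefficient on the left is obtained from $\ini_\phi(\tau_\sigma)$ by multiplying each $h\in H$ by the leading coefficient of $\eta_t(h)$. So $\ini_\phi(\tau_\sigma)$ is a monomial.
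\end{proof}

\subsection{Proof of fibering}

We recall the statement of Theorem~\ref{thm: intro_fiber}.

\begin{theorem}
For every filling $L$ of $\Sigma_\varphi(\la)$, the map $\theta$ extends to a smooth fibration $L\to S^1$. Its fiber $F$ satisfies $\chi(F)=-\tb(\la)$, where $\la$ is oriented as $\partial F$.
\end{theorem}

\begin{proof}
The boundary of $L$ is a nonempty union of tori. So $L$ is simple homotopy equivalent to a 2-complex with one vertex, $n+1$ edges and $n$ faces. Since $\phi\neq0$, some edge $x$ has $\phi(x)\neq0$. Given $\sigma$, let $A$ be the square matrix over $\C[H]$ obtained from the differential $C^1\to C^2$ by deleting the block belonging to $x$. Up to a monomial,
\[
\tau_\sigma=\frac{\det A}{\det(x\,\sigma(x)-1)}.
\]
The initial form of the denominator is a monomial. By Lemma~\ref{lem: monic}, the same is true of the numerator. Neither can therefore vanish under the substitution $h\mapsto s^{\phi(h)}$, and this implies $H^*(L;\sigma\otimes\C(s))=0$.

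By Theorem~\ref{thm: FV}, the class $\phi$ is induced by a fibration $L\to S^1$. On each boundary torus this fibration is homotopic to $\theta$, by Lemma~\ref{lem: character}. Homotopic fibrations of a torus are isotopic, so we may assume that it extends $\theta$.

It remains to find $\chi(F)$. Take $\sigma$ to be trivial and write $\tau=\tau_\sigma$. The torsion of a mapping torus is the zeta function of its monodromy \cite{Mi, Tu}. In particular, $\ini_\phi(\tau)$ and $\ini_{-\phi}(\tau)$ are scalar multiples of elements $h_-,h_+\in H$ with
\[
\phi(h_+)-\phi(h_-)=-\chi(F).
\]

Now specialize \eqref{eq: zeta} along the map $\C[H]\to\C(s)$ given by $h\mapsto\eta_s(h)^{-1}$. The sheaf $\SG$ becomes $\SF\otimes\mathcal L_s^{-1}$. Accordingly, $P$ becomes $\Hom(\SF_0,\SF_0)\otimes\C(s)$, and $M$ becomes $s^{-1}$ times an automorphism that does not depend on $s$. We obtain
\begin{equation}\label{eq: two_variable}
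\tau(\eta_t/\eta_s)=a(t)\,b(s)\,z(t/s)
\end{equation}
for nonzero rational functions $a,b,z$. Here $z(0)=1$, and $z(w)$ grows like $w^d$ at infinity, where $d=-\chi(\Hom(\SF_0,\SF_0))$.

Substitute $t=y^i$ and $s=y^j$ in \eqref{eq: two_variable}, for distinct positive integers $i$ and $j$, and compare orders of vanishing at $y=0$. If $a_0$ and $b_0$ are the orders of $a$ and $b$ at zero, we find
\begin{align*}
(i-j)\,\phi(h_-)&=ia_0+jb_0&&\text{for all }i>j,\\
(i-j)\,\phi(h_+)&=ia_0+jb_0+(i-j)d&&\text{for all }i<j.
\end{align*}
The first line gives $a_0=-b_0=\phi(h_-)$. The second then gives $d=\phi(h_+)-\phi(h_-)$. Hence $\chi(F)=\chi(\Hom(\SF_0,\SF_0))$.

Finally, $\SF_0$ is a compactly supported sheaf of microlocal rank one on $\la$. By \cite{NRSSZ}, its endomorphism complex has a model with one generator of degree $|c|+1$ for each Reeb chord $c$, together with generators of degrees zero and one for each component of $\la$. Its Euler characteristic is $-\sum_c(-1)^{|c|}=-\tb(\la)$. The orientation of $\la$ here is given by the parity of the Maslov potential. That potential extends over $L$, so this is the boundary orientation of $F$, up to an overall reversal that does not affect $\tb$.
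\end{proof}

\begin{thebibliography}{NRSSZ}

\bibitem[AK]{AK} M. Abouzaid and T. Kragh, \emph{Simple homotopy equivalence of nearby Lagrangians}, Acta Math. 220 (2018).

\bibitem[Ag]{Ag} I. Agol, \emph{Bounds on exceptional Dehn filling}, Geom. Topol. 4 (2000).

\bibitem[BL]{BL} A. Bartels and W. L\"uck, \emph{The Borel conjecture for hyperbolic and CAT(0)-groups}, Ann. of Math. 175 (2012).

\bibitem[BCG]{BCG} G. Besson, G. Courtois, and S. Gallot, \emph{In\'egalit\'es de Milnor--Wood g\'eom\'etriques}, Comment. Math. Helv. 82 (2007).

\bibitem[Bo]{Bo} F. Bonahon, \emph{Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 16 (1983).

\bibitem[CGHS]{CGHS} C. Cao, N. Gallup, K. Hayden, and J. Sabloff, \emph{Topologically distinct Lagrangian and symplectic fillings}, Math. Res. Lett. 21 (2014).

\bibitem[Ca]{Ca} R. Casals, \emph{Algebraic and geometric aspects of Demazure weaves}, arXiv:2611.17155.

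\bibitem[CG]{CG} R. Casals and H. Gao, \emph{Infinitely many Lagrangian fillings}, Ann. of Math. 195 (2022).

\bibitem[Ch]{Ch} B. Chantraine, \emph{Lagrangian concordance of Legendrian knots}, Algebr. Geom. Topol. 10 (2010).

\bibitem[CDGG]{CDGG} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini, and R. Golovko, \emph{Floer theory for Lagrangian cobordisms}, J. Differential Geom. 114 (2020).

\bibitem[Da]{Da} M. Damian, \emph{On the topology of monotone Lagrangian submanifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[DR]{DR} G. Dimitroglou Rizell, \emph{Lifting pseudo-holomorphic polygons to the symplectisation of $P\times\R$ and applications}, Quantum Topol. 7 (2016).

\bibitem[EK]{EK} T. Ekholm and T. K\'alm\'an, \emph{Isotopies of Legendrian 1-knots and Legendrian 2-tori}, J. Symplectic Geom. 6 (2008).

\bibitem[EL]{EL} T. Ekholm and Y. Lekili, \emph{Duality between Lagrangian and Legendrian invariants}, Geom. Topol. 27 (2023).

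\bibitem[EGL]{EGL} Y. Eliashberg, S. Ganatra, and O. Lazarev, \emph{Flexible Lagrangians}, Int. Math. Res. Not. (2020).

\bibitem[EGH]{EGH} Y. Eliashberg, A. Givental, and H. Hofer, \emph{Introduction to symplectic field theory}, Geom. Funct. Anal., Special Volume (2000).

\bibitem[FV]{FV} S. Friedl and S. Vidussi, \emph{A vanishing theorem for twisted Alexander polynomials with applications to symplectic 4-manifolds}, J. Eur. Math. Soc. 15 (2013).

\bibitem[FPS]{FPS} D. Futer, J. Purcell, and S. Schleimer, \emph{Effective bilipschitz bounds on drilling and filling}, Geom. Topol. 26 (2022).

\bibitem[GPS]{GPS} S. Ganatra, J. Pardon, and V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).

\bibitem[GKS]{GKS} S. Guillermou, M. Kashiwara, and P. Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).

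\bibitem[HK]{HK} C. Hodgson and S. Kerckhoff, \emph{The shape of hyperbolic Dehn surgery space}, Geom. Topol. 12 (2008).

\bibitem[HR]{HR} J. Hughes and A. Roy, \emph{Legendrian doubles, twist spuns, and clusters}, arXiv:2505.17901.

\bibitem[JO]{JO} W. Jaco and U. Oertel, \emph{An algorithm to decide if a 3-manifold is a Haken manifold}, Topology 23 (1984).

\bibitem[JT]{JT} X. Jin and D. Treumann, \emph{Brane structures in microlocal sheaf theory}, J. Topol. 17 (2024).

\bibitem[Li]{Li} W. Li, \emph{Lagrangian cobordism functor in microlocal sheaf theory I}, arXiv:2108.10914.

\bibitem[MP]{MP} P. Menal-Ferrer and J. Porti, \emph{Higher-dimensional Reidemeister torsion invariants for cusped hyperbolic 3-manifolds}, J. Topol. 7 (2014).

\bibitem[Mi]{Mi} J. Milnor, \emph{Infinite cyclic coverings}, in Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968.

\bibitem[M\"u]{Mu} W. M\"uller, \emph{The asymptotics of the Ray--Singer analytic torsion of hyperbolic 3-manifolds}, in Metric and Differential Geometry, Progr. Math. 297, Birkh\"auser, 2012.

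\bibitem[My]{My} R. Myers, \emph{Simple knots in compact, orientable 3-manifolds}, Trans. Amer. Math. Soc. 273 (1982).

\bibitem[NRSSZ]{NRSSZ} L. Ng, D. Rutherford, V. Shende, S. Sivek, and E. Zaslow, \emph{Augmentations are sheaves}, Geom. Topol. 24 (2020).

\bibitem[Ra]{Ra} M. S. Raghunathan, \emph{On the first cohomology of discrete subgroups of semisimple Lie groups}, Amer. J. Math. 87 (1965).

\bibitem[STWZ]{STWZ} V. Shende, D. Treumann, H. Williams, and E. Zaslow, \emph{Cluster varieties from Legendrian knots}, Duke Math. J. 168 (2019).

\bibitem[Th]{Th} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem[TV]{TV} B. To\"en and M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).

\bibitem[Tu]{Tu} V. Turaev, \emph{Torsions of 3-dimensional manifolds}, Progr. Math. 208, Birkh\"auser, 2002.

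\end{thebibliography}

\end{document}
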